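# A counterexample to Erdős's conjecture on four-cycles in the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős conjectured that a $C_4$-free subgraph of the hypercube $Q_n$ contains at most a $1/2+o(1)$ fraction of its edges. We disprove this conjecture. There is an absolute constant $\varepsilon>0$ such that every $Q_n$ has a $C_4$-free subgraph with at least $(1/2+\varepsilon)n2^{n-1}$ edges. The proof is self-contained and uses no computer calculation.

## 1. Introduction

Identify the vertices of $Q_n$ with the subsets of $[n]$. *Layer $j$* consists of the edges between sets of sizes $j$ and $j+1$. Every four-cycle is a coordinate square, with two edges in each of two consecutive layers. For $n\ge2$, the even layers therefore form a $C_4$-free graph with half of the $n2^{n-1}$ edges.

Let $\operatorname{ex}(Q_n,C_4)$ be the maximum number of edges in a $C_4$-free subgraph of $Q_n$. Averaging over facets shows that $\operatorname{ex}(Q_n,C_4)/(n2^{n-1})$ is nonincreasing. Denote its limit by $\pi_\square(C_4)$. Erdős conjectured that $\pi_\square(C_4)=1/2$, and offered 100 dollars for a proof or disproof [8, 9].

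**Previous results.** The best known lower bound is due to Brass, Harborth and Nienborg [4]:
$$\operatorname{ex}(Q_n,C_4)\ge (n+\sqrt n)2^{n-2}$$
when $n$ is a power of $4$. They obtain the same bound with $0.9\sqrt n$ in place of $\sqrt n$ for all $n\ge9$. These constructions have limiting density $1/2$.

Successive upper bounds on $\pi_\square(C_4)$ are about $0.623$ (Chung [5]), $0.62256$ (Thomason and Wagner [15]), $0.6068$ (Balogh, Hu, Lidický and Liu [3]) and $0.60318$ (Baber [2]). Most recently, Zhou, Ma, Yang, Ren, Yang and Li [16] obtained $0.59088405$ and proved that $\operatorname{ex}(Q_7,C_4)=304$.

**New result.** We show that the conjecture is false.

**Theorem 1.** *There is a constant $\varepsilon>0$ such that, for every $n\ge1$,*
$$\operatorname{ex}(Q_n,C_4)\ge\left(\tfrac12+\varepsilon\right)n2^{n-1}.$$
*Equivalently, $\pi_\square(C_4)>1/2$.*

The constant is effective but extremely small, and we do not try to optimize it.

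The theorem also shows that small dimensions are misleading. For $n\le7$ the extremal number is attained by graphs meeting every square in an odd number of edges [6, 16]. Such graphs have at most $(n+\sqrt n)2^{n-2}$ edges [6], so for large $n$ they are not even asymptotically extremal.

**Outline.** We start with the even layers, add some edges in the odd layers, and delete fewer edges from the even layers.

1. Section 2 uses random vectors over $\mathbb F_2$ to turn one finite pattern of additions and deletions, called a *gadget*, into a modification of positive density. The price is that layer $t$ of the gadget is counted with weight $2^{t^2+t}$.
2. Section 3 constructs a profitable pattern as an abstract graph. Two added edges at a vertex force the deletion of only one of the two opposite edges, and we choose that edge by a tournament. The resulting factor of two exactly pays for the weights. Using two different vertex degrees then gives a strict gain, in the ratio $72:69$.
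3. Sections 4 and 5 realize the abstract pattern inside a hypercube, by passing to a finite cover and then to a large box.

The use of random vectors follows Ellis, Ivan and Leader [7] and Grebennikov and Marciano [10]. Section 4 adapts ideas from the theory of cube complexes [11, 14], the extension of partial automorphisms [12, 13], and retractable groups [1]. We prove everything that we need from these sources.

## 2. From a finite gadget to a dense subgraph

All graphs are simple. A *graded graph* is a finite graph $\Gamma$ with a level function $\ell:V(\Gamma)\to\{0,1,\dots,49\}$ such that every edge joins consecutive levels. Let $V_t$ be the set of vertices at level $t$, and let $E_t$ be the set of edges between levels $t$ and $t+1$.

Edges of $E_t$ are *plus edges* if $t$ is odd and *minus edges* if $t$ is even. Thus, at a vertex of odd level, plus edges go up and minus edges go down. At a vertex of even level the reverse holds.

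Put $\omega_t=2^{t^2+t}$ and define the *surplus*
$$
\sigma(\Gamma)=\sum_{t\text{ odd}}\omega_t|E_t|-\sum_{t\text{ even}}\omega_t|E_t|-\sum_t\omega_t|V_t|.
$$

A *gadget* is a graded graph $H$ that is a subgraph of some $Q_{2a}$, has $|X|=a+\ell(X)$ for every vertex $X$, and satisfies the following condition.

> **(G)** If $XY$ and $XZ$ are distinct plus edges and $X^*$ is the fourth vertex of their square in $Q_{2a}$, then at least one of $YX^*$ and $ZX^*$ is a minus edge of $H$.

Write $\gamma_j=\prod_{i=1}^j(1-2^{-i})$ and $\gamma=\lim_j\gamma_j>0$.

**Proposition 2.** *If $H\subseteq Q_{2a}$ is a gadget, then*
$$\pi_\square(C_4)\ge\frac12+\frac{\gamma\,\sigma(H)}{50\cdot2^{a^2+a}}.$$

*Proof.* Let $n$ be large, and start with all even layers of $Q_n$. For each multiple $b$ of $50$ with $n/4\le b\le3n/4$, we modify the graph on the *block* of sets with sizes $b,\dots,b+49$. These blocks are disjoint.

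**Construction in one block.** Let $\mathcal V=\mathbb F_2^{\,b+a}$ and fix a subspace $W\cong\mathbb F_2^{\,2a}$. For $X\subseteq[2a]$, let $W_X$ be the corresponding coordinate subspace of $W$. Choose $v_1,\dots,v_n\in\mathcal V$ independently and uniformly. Write $\langle S\rangle$ for the span of $(v_i)_{i\in S}$.

Call a set $S$ in the block *good* if $(v_i)_{i\in S}$ is linearly independent and $\langle S\rangle+W=\mathcal V$. A good set of size $b+t$ satisfies
$$\dim(\langle S\rangle\cap W)=a+t.\tag{1}$$
Say that $S$ has *label* $X$ if $S$ is good and $\langle S\rangle\cap W=W_X$. Make three changes.

1. Add every edge whose two ends have labels forming a plus edge of $H$.
2. Delete every edge whose two ends have labels forming a minus edge of $H$.
3. Delete every even-layer edge with one end labelled by a vertex of $H$ and the other end not good.

Since $b$ is even, (1) shows that additions occur in odd layers and deletions in even layers. Let $G$ be the graph obtained after modifying all the blocks.

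**The graph $G$ is $C_4$-free.** Suppose that $G$ contains a square $S_0\subset S_1,S_2\subset S_3$. Its two odd-layer edges meet at $S_0$ or at $S_3$, and both were added. Hence their common end has a label $X$, and $S_1,S_2$ have labels $Y,Z$, where $XY$ and $XZ$ are plus edges of $H$. We do not yet know that $Y\ne Z$.

No even-layer edge leaves a block, so the fourth vertex lies in the same block. It is good, since otherwise rule 3 would have deleted the other two edges. Thus all four vertices are good.

The vectors indexed by $S_3$ are independent, so $\langle S_0\rangle=\langle S_1\rangle\cap\langle S_2\rangle$. Therefore $S_0$ has label $Y\cap Z$, and (1) gives $Y\ne Z$. Also $\langle S_3\rangle\cap W$ contains $W_{Y\cup Z}$, with equality by (1).

The four labels consequently form a square of $Q_{2a}$. By (G), rule 2 deleted an edge of our square. This is a contradiction.

**The number of edges.** Put $\kappa=2^{-a^2-a}$. Fix $X\in V_t(H)$ and a set $S$ of size $b+t$.

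The subspaces $U$ with $U\cap W=W_X$ and $U+W=\mathcal V$ correspond to the complements of $W/W_X$ in $\mathcal V/W_X$. There are $2^{(a-t)(b-a)}$ of them. Each has codimension $a-t$, so $(v_i)_{i\in S}$ is a basis of a given one with probability $2^{-(a-t)(b+t)}\gamma_{b+t}$. Hence
$$\Pr(S\text{ has label }X)=\gamma_{b+t}\,2^{t^2-a^2}.\tag{2}$$
Condition on this event and on $U=\langle S\rangle$.

- Let $XY\in E_t(H)$ and $i\notin S$. Then $S\cup\{i\}$ has label $Y$ exactly when $v_i\in(U+W_Y)\setminus U$. This has conditional probability $2^{t-a}$.
- Let $t$ be even and $i\notin S$. Then $S\cup\{i\}$ is not good exactly when $v_i\in U$. This also has conditional probability $2^{t-a}$.
- Let $t$ be odd and $i\in S$. Then $\langle S\setminus\{i\}\rangle$ is a uniformly random hyperplane of $U$. By counting dimensions, $S\setminus\{i\}$ is not good exactly when this hyperplane contains $W_X$. This has conditional probability
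$$\frac{2^{b-a}-1}{2^{b+t}-1}\le2^{-a-t}\le2^{t-a}.$$

Multiplying (2) by $2^{t-a}$ gives $\gamma_{b+t}\kappa\omega_t$. Thus each edge in $E_t(H)$ adds or deletes, in expectation, this fraction of layer $b+t$. Under rule 3, each vertex in $V_t(H)$ deletes, in expectation, at most this fraction of the even layer adjacent to level $b+t$.

Layer $j$ has $n\binom{n-1}{j}$ edges. The binomial distribution is concentrated near $n/2$ and is asymptotically equidistributed modulo $50$. So, for each fixed $t$, the layers $b+t$ of all the blocks together contain $(1/50+o(1))n2^{n-1}$ edges. Also $\gamma_{b+t}=\gamma+o(1)$ uniformly. It follows that
$$\frac{\mathbb E\,e(G)}{n2^{n-1}}\ge\frac12+\frac{\gamma\kappa\,\sigma(H)}{50}-o(1).$$
Some outcome has at least the expected number of edges. $\square$

It remains to find one gadget with positive surplus.

## 3. An abstract gadget

Write $E(x)$ for the set of edges at a vertex $x$. A *transport* on a graph assigns, to each ordered pair $(x,y)$ of adjacent vertices, a partial injection $\varphi_{xy}$ from $E(x)$ to $E(y)$, subject to two conditions.

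> **(T1)** $\varphi_{yx}=\varphi_{xy}^{-1}$ and $\varphi_{xy}(xy)=xy$.
>
> **(T2)** For distinct edges $xy$ and $xz$, at most one of $\varphi_{xy}(xz)$ and $\varphi_{xz}(xy)$ is defined.

The relation $\varphi_{xy}(xz)=yw$, with $z\ne y$, records that $xz$ and $yw$ are to become opposite edges of a square.

**Proposition 3.** *There is a connected graded graph $\Gamma$ with $\sigma(\Gamma)>0$ and a transport satisfying the following condition.*

> **(G′)** For distinct plus edges $xy$ and $xz$, one of $\varphi_{xy}(xz)$ and $\varphi_{xz}(xy)$ is defined and is a minus edge.

*Proof.* **The graph.** Let $N$ be a sufficiently large power of $2$, and put
$$n_t=N2^{-t^2},\qquad A_t=2^{52-t},\qquad B_t=2^{52+t}.$$
Then
$$n_tA_t=n_{t+1}B_{t+1}=N2^{52}/\omega_t.\tag{3}$$
Level $t$ has $3n_t$ *heavy* vertices and $4n_t$ *light* vertices.

The table prescribes the numbers of neighbours of a vertex at level $t$ in each adjacent layer. Entries are multiplied by $A_t$ for edges going up and by $B_t$ for edges going down.

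| Edges | Vertex | Heavy neighbours | Light neighbours |
|---|---|---:|---:|
| plus | heavy | 8 | 4 |
| plus | light | 3 | 6 |
| minus | heavy | 15 | 0 |
| minus | light | 0 | 6 |

For each pair of vertex classes at consecutive levels, the two sides prescribe the same total number of edges. This follows from (3) and $3\cdot4=4\cdot3$.

The required biregular bipartite graphs therefore exist when $N$ is large. Indeed, suppose the parts have sizes $p,q$ and the degrees are $d,d'$, where $pd=qd'$ and $d\le q$. Join vertex $i$ of the first part to the vertices $id,\dots,id+d-1\pmod q$ of the second.

**The surplus.** Each of the $24$ plus layers has $(3\cdot12+4\cdot9)n_tA_t=72n_tA_t$ edges. Each of the $25$ minus layers has $(3\cdot15+4\cdot6)n_tA_t=69n_tA_t$ edges. By (3), and since $n_t\omega_t=N2^t$,
$$
\sigma(\Gamma)=N2^{52}(24\cdot72-25\cdot69)-7N\sum_{t=0}^{49}2^t
>3N2^{52}-7N2^{50}>0.
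$$

**The tournaments.** Let $x$ be a vertex at level $t$ that has plus edges, so $1\le t\le48$. Put $u=A_t$ if $t$ is odd and $u=B_t$ if $t$ is even. This is an even integer.

Suppose that $xy$ is a plus edge. Since $A_{t+1}=A_t/2$ and $B_{t-1}=B_t/2$, the number of minus edges at $y$ is
$$15u/2\quad\text{if $y$ is heavy},\qquad 3u\quad\text{if $y$ is light}.\tag{4}$$
We construct a tournament on the plus-neighbours of $x$ in which the out-degree of each $y$ is at most its number (4) of minus edges.

Any set of size $m$ carries a tournament with all out-degrees at most $m/2$. Use such tournaments within the heavy neighbours and within the light neighbours. Orient the remaining pairs as follows.

- If $x$ is light, it has $3u$ heavy and $6u$ light plus-neighbours. Let every heavy neighbour beat every light one. Heavy neighbours then have out-degree at most $3u/2+6u=15u/2$. Light neighbours have out-degree at most $3u$.
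- If $x$ is heavy, it has $8u$ heavy and $4u$ light plus-neighbours. Split each class into eight equal parts. Let the $i$th light part beat the $i$th heavy part, and let heavy beat light in all other pairs. Heavy neighbours then have out-degree at most $4u+7u/2=15u/2$. Light neighbours have out-degree at most $2u+u=3u$.

**The transport.** For each ordered pair $(x,y)$ forming a plus edge, we can now choose an injection
$$\iota_{xy}:\{xz:\ y\text{ beats }z\text{ in the tournament at }x\}\longrightarrow\{\text{minus edges at }y\}.$$
Let $\varphi_{xy}$ be the union of $\iota_{xy}$, $\iota_{yx}^{-1}$ and the map $xy\mapsto xy$. These three maps have disjoint domains and disjoint images. If $xy$ is a minus edge, let $\varphi_{xy}$ consist only of $xy\mapsto xy$.

Condition (T1) is immediate. Condition (T2) holds if either edge is a minus edge, because a minus edge transports no other edge. For two plus edges $xy$ and $xz$, the value $\varphi_{xy}(xz)$ is defined exactly when $y$ beats $z$. This gives both (T2) and (G′).

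Finally, surplus is additive over components, so we may pass to a component with positive surplus. $\square$

## 4. Realizing a transport by parallelograms

A *cover* of a connected graph $\Gamma$ is a nonempty graph with a homomorphism to $\Gamma$ that is bijective on the edges at each vertex. Transports and level functions lift to covers. In a finite cover, all vertices and edges of $\Gamma$ have the same number of preimages.

**Theorem 4.** *Let $\Gamma$ be a finite connected graph with a transport. There are a finite cover $\widehat\Gamma$ and an injection $F:V(\widehat\Gamma)\to\mathbb Z^k$, for some $k$, such that in $\widehat\Gamma$*
$$\varphi_{xy}(xz)=yw,\quad z\ne y\qquad\Longrightarrow\qquad F(w)-F(y)=F(z)-F(x).\tag{5}$$

We use the following theorem of Hrushovski [13]. The short proof is due to Herwig and Lascar [12].

**Lemma 5.** *Every finite graph $J$ is an induced subgraph of a finite graph $K$ such that every isomorphism between induced subgraphs of $J$ extends to an automorphism of $K$.*

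*Proof.* Choose $q\ge2$ at least as large as the maximum degree of $J$. Represent each vertex by the $q$-set consisting of its incident edges and some private extra points. Let $K$ be the graph on all $q$-subsets of the resulting ground set, with distinct sets adjacent when they intersect.

Two representing sets share one point if their vertices are adjacent, and are otherwise disjoint. No point belongs to three of them. An isomorphism between induced subgraphs of $J$ therefore preserves the sizes of all cells in the corresponding Venn diagrams. Hence it is induced by a permutation of the ground set, which gives an automorphism of $K$. $\square$

*Proof of Theorem 4.* We may assume that $\Gamma$ has an edge. Let $\Delta$ be its maximum degree. Let $T$ be its universal covering tree, with the lifted transport. The deck group $\Pi$ is a finitely generated free group. It preserves the transport and acts freely on the vertices and edges of $T$, with quotient $\Gamma$.

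### Step 1. Walls

Form an auxiliary graph on the pairs $(x,e)$ with $x\in V(T)$ and $e\in E(x)$. Join $(x,e)$ to $(y,\varphi_{xy}(e))$ whenever the latter is defined. Call the components of this graph *walls*.

A pair $(x,e)$ has at most one neighbour over each neighbour of $x$. Paths in a wall therefore project to nonbacktracking walks in $T$, which are paths. Thus each wall $h$ projects isomorphically onto a subtree $T_h$ of $T$.

By (T1), the two pairs containing an edge $e$ lie in the same wall, which we denote by $h(e)$. Put
$$M(x)=\{h(e):e\in E(x)\}=\{h:x\in T_h\}.$$
Since walls project isomorphically onto subtrees, we have:

> **(W1)** Distinct edges at a vertex belong to distinct walls.
>
> **(W2)** For adjacent $x,y$ and $e\in E(x)$, the edge $\varphi_{xy}(e)$ is defined if and only if $h(e)\in M(y)$. In that case its wall is $h(e)$.

Two distinct walls *cross* if their subtrees intersect. This defines the *crossing graph*, on which $\Pi$ acts by automorphisms.

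### Step 2. A periodic colouring

Call two edges of $T$ *close* if an end of one is within distance $2\Delta$ of an end of the other.

We claim that there are a finite graph $K$, a finite-index subgroup $\Pi_0\le\Pi$, and a $\Pi_0$-invariant colouring $\chi:E(T)\to V(K)$ such that, for close edges $e$ and $f$,
$$
\begin{aligned}
\chi(e)=\chi(f)&\iff h(e)=h(f),\\
\chi(e)\chi(f)\in E(K)&\iff h(e)\text{ and }h(f)\text{ cross}.
\end{aligned}\tag{6}
$$

Fix a free basis of $\Pi$ and a set $E^*$ containing one edge from each orbit. Only finitely many edges are close to an edge of $E^*$. Choose $m$ so that all of them have the form $\alpha e$, with $e\in E^*$ and $\alpha\in\Pi$ of word length at most $m$. Let $J$ be the subgraph of the crossing graph induced on
$$\{h(\alpha e):e\in E^*,\ |\alpha|\le m\},$$
and take $K\supseteq J$ from Lemma 5.

Each basis element $\alpha$ maps $J\cap\alpha^{-1}J$ isomorphically onto $\alpha J\cap J$. Extend this map to an automorphism $\rho(\alpha)$ of $K$. As $\Pi$ is free, these choices define a homomorphism $\rho:\Pi\to\operatorname{Aut}(K)$. Induction on word length gives
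$$\rho(\alpha)h(e)=h(\alpha e)\qquad(e\in E^*,\ |\alpha|\le m).$$

Define $\chi(\alpha e)=\rho(\alpha)h(e)$ for all $\alpha\in\Pi$ and $e\in E^*$. Then $\chi(f)=h(f)$ whenever $f$ is close to an edge of $E^*$. Since $J$ is induced in $K$, this proves (6) when $e\in E^*$. The general case follows from $\chi(\alpha f)=\rho(\alpha)\chi(f)$. Taking $\Pi_0=\ker\rho$ proves the claim.

Write $D=V(K)$ for the set of colours. By (W1), (W2) and (6), transport preserves colours, and distinct edges at a vertex have distinct colours that are adjacent in $K$.

### Step 3. Commuting involutions

A *state* is a pair $(x,I)$ with $x\in V(T)$ and $I\subseteq M(x)$. Join two states $(x,I)$ and $(y,I')$ if $xy\in E(T)$ and $I\triangle I'=\{h(xy)\}$. As in Step 1, a path of states projects to a path in $T$.

Each state has at most one neighbour with a smaller set. Indeed, suppose that $(x,I)$ has two such neighbours, over distinct vertices $y$ and $z$. Then
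$$h(xz)\in I\setminus\{h(xy)\}\subseteq M(y),$$
and similarly $h(xy)\in M(z)$. By (W2), this contradicts (T2).

Along a path of states, $|I|$ thus changes by one at each step and has no interior local maximum. This has two consequences:

- every path of states has length at most $2\Delta$;
- distinct states of the form $(x,\varnothing)$ lie in distinct components.

Write $[x,I]$ for the component of $(x,I)$. Call a colour $c$ *active* at a component $\xi$ if $\xi$ contains a state $(x,I)$ such that some $e\in E(x)$ has colour $c$. In that case set
$$s_c\xi=[x,\ I\triangle\{h(e)\}].$$
If $c$ is not active at $\xi$, set $s_c\xi=\xi$.

*The map $s_c$ is well defined.* Suppose that $(x',I')$ and $e'$ are another choice. A path of length at most $2\Delta$ joins the two states. Hence $e$ and $e'$ are close, and (6) gives $h(e)=h(e')=:h$. The subtree $T_h$ contains $x$ and $x'$, so it contains the projection of the whole path. Toggling $h$ in every state of this path gives a path from $(x,I\triangle\{h\})$ to $(x',I'\triangle\{h\})$, as required.

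Clearly $s_c^2=1$. If $xy$ has colour $c$, then
$$s_c[x,\varnothing]=[x,\{h(xy)\}]=[y,\varnothing].$$

*If $c$ and $c'$ are adjacent in $K$, then $s_c$ and $s_{c'}$ commute.* First suppose that both colours are active at $\xi$. Choose witnessing states over vertices $x,x'$, with edges $e,e'$ of colours $c,c'$. These edges are close, so their walls $h,h'$ cross by (6).

Take $p\in T_h\cap T_{h'}$, and let $z$ be the vertex nearest to $p$ on the path from $x$ to $x'$. Then $z$ lies on the paths from $p$ to both $x$ and $x'$, so $z\in T_h\cap T_{h'}$. The path between the witnessing states contains a state $(z,I)$. By (6), the edges at $z$ in the walls $h,h'$ have colours $c,c'$. Consequently
$$s_cs_{c'}\xi=[z,\ I\triangle\{h,h'\}]=s_{c'}s_c\xi.$$
This also shows that both colours are active at $s_c\xi$ and at $s_{c'}\xi$.

Next suppose that only one of the colours, say $c$, is active at $\xi$. Then $c$ is active at $s_c\xi$. If $c'$ were active there too, the preceding paragraph would make it active at $s_c^2\xi=\xi$. Hence $s_{c'}$ fixes both $\xi$ and $s_c\xi$, and both products send $\xi$ to $s_c\xi$. If neither colour is active, both products fix $\xi$. This proves the commutation.

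The group $\Pi_0$ acts on the components, with finitely many orbits, and commutes with each $s_c$. Let $\Omega$ be the finite set of orbits, on which the maps $s_c$ now act. Let $\Gamma_0=T/\Pi_0$, a finite edge-coloured cover of $\Gamma$.

The map $x\mapsto[x,\varnothing]$ is injective and equivariant, so it identifies $V(\Gamma_0)$ with a subset of $\Omega$. We have shown:

> **(S1)** If an edge $xy$ of $\Gamma_0$ has colour $c$, then $s_cx=y$.
>
> **(S2)** If distinct edges at a vertex of $\Gamma_0$ have colours $c,c'$, then $c\ne c'$ and $s_cs_{c'}=s_{c'}s_c$.

### Step 4. Coordinates

Let $\mathcal G$ be the finite group of all families $g=(g_P)_{P\subseteq D}$ of permutations of $\Omega$, with componentwise multiplication. For $c\in D$, define $\tau_c\in\mathcal G$ by
$$(\tau_c)_P=\begin{cases}s_c,&c\in P,\\ 1,&c\notin P.\end{cases}$$
Then $\tau_c^2=1$, and $\tau_c$ commutes with $\tau_{c'}$ whenever $s_c$ commutes with $s_{c'}$. Define the subgroup
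$$\mathcal G_c=\{g:\ g_\varnothing=1\text{ and }g_P=g_{P\setminus\{c\}}\text{ for all }P\subseteq D\}.$$
We have
$$\tau_{c'}\in\mathcal G_c\quad(c'\ne c),\qquad\qquad\bigcap_{c\in D}\mathcal G_c=\{1\}.\tag{7}$$
The second assertion follows by deleting the elements of $P$ one at a time.

Let $\widehat\Gamma$ have vertex set $V(\Gamma_0)\times\mathcal G$. Join $(x,g)$ to $(y,\tau_cg)$ whenever $xy$ is an edge of colour $c$. This is a finite cover of $\Gamma_0$, and hence of $\Gamma$. Assign to $(x,g)$ the list
$$\Bigl(g_D^{-1}x,\ \ (\mathcal G_c\,g)_{c\in D}\Bigr).$$
Each entry ranges over a finite set. Replace it by the corresponding standard basis vector, and let $F(x,g)$ be the concatenation of these vectors.

By (7), the cosets determine $g$. The first entry then determines $x$. Thus $F$ is injective.

Along an edge of colour $c$, the first entry is unchanged, because $(s_cg_D)^{-1}y=g_D^{-1}x$ by (S1). The cosets of $\mathcal G_{c'}$ with $c'\ne c$ are unchanged by (7). So only the $\mathcal G_c$-coset changes.

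Finally, let $x,y,z,w$ be vertices of $\widehat\Gamma$ as in (5). The edges $xz$ and $yw$ have the same colour $c$, while $xy$ has a colour $c'\ne c$. By (S2), the group coordinates of $x,z,y,w$ are, respectively,
$$g,\qquad\tau_cg,\qquad\tau_{c'}g,\qquad\tau_c\tau_{c'}g=\tau_{c'}\tau_cg$$
for some $g$. Since $\tau_{c'}\in\mathcal G_c$, both steps $x\to z$ and $y\to w$ replace the coset $\mathcal G_cg$ by $\mathcal G_c\tau_cg$. This proves (5). $\square$

## 5. Proof of Theorem 1

Take $\Gamma$ from Proposition 3, and take $\widehat\Gamma$ and $F$ from Theorem 4. The surplus of $\widehat\Gamma$ is a positive multiple of $\sigma(\Gamma)$, so it is positive.

Append the level to $F$ as a last coordinate, so that $F$ now takes values in $\mathbb Z^{k+1}$. If $xy$ and $xz$ are plus edges and $yw$ is a minus edge, then $\ell(w)-\ell(y)=\ell(z)-\ell(x)$. Thus (G′) and (5) give the following property.

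> **(G″)** For distinct plus edges $xy$ and $xz$ of $\widehat\Gamma$, there is a vertex $w$, joined to $y$ or $z$ by a minus edge, with $F(w)=F(y)+F(z)-F(x)$.

Let $d_1,\dots,d_r$ be the distinct vectors $F(y)-F(x)$, where $xy$ is an edge and $\ell(y)=\ell(x)+1$. Each has last coordinate $1$. Let $\mathbf e_1,\dots,\mathbf e_r$ be the standard basis of $\mathbb Z^r$, and consider the box $\mathcal B=\{0,\dots,R\}^r$.

For each $\beta\in\mathbb Z^{k+1}$, define a graded graph $H_\beta$. Its vertices are the points $p\in\mathcal B$ for which
$$\sum_{i=1}^r p_id_i=F(x)+\beta\tag{8}$$
for some $x\in V(\widehat\Gamma)$. This $x$ is unique, since $F$ is injective. We say that $p$ *lies over* $x$, and give $p$ the level $\ell(x)$. Join two vertices $p$ and $p+\mathbf e_i$ if they lie over adjacent vertices. Only finitely many of the graphs $H_\beta$ are nonempty.

**Some $H_\beta$ has positive surplus.** Given $p$ and $x$, exactly one $\beta$ satisfies (8). Summing over $\beta$, each vertex of $\widehat\Gamma$ therefore has $(R+1)^r$ vertices over it. Similarly, each edge has $R(R+1)^{r-1}$ edges over it. Hence, as $R\to\infty$,
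$$\sum_\beta\sigma(H_\beta)=(R+1)^r\sigma(\widehat\Gamma)+O(R^{r-1}).$$
We may therefore fix $R$ and $\beta$ with $\sigma(H_\beta)>0$.

**The square condition holds.** Two distinct plus edges at a vertex $p$ go both up or both down. Their other ends are thus $p+\delta\mathbf e_i$ and $p+\delta\mathbf e_j$, where $\delta\in\{1,-1\}$ and $i\ne j$. Since $d_i\ne d_j$, they lie over distinct plus edges $xy$ and $xz$ of $\widehat\Gamma$.

The fourth corner $p+\delta(\mathbf e_i+\mathbf e_j)$ belongs to the box. By (8), it lies over the vertex $w$ given by (G″). It is therefore joined by a minus edge to $p+\delta\mathbf e_i$ or to $p+\delta\mathbf e_j$.

**Embedding in a hypercube.** Send $p$ to the set
$$X(p)=\{(i,j):1\le i\le r,\ 1\le j\le p_i\}\subseteq[r]\times[R].$$
This map is injective. It sends edges of the box to edges of $Q_{rR}$, and unit squares to squares. The last coordinate of (8) gives $|X(p)|=\ell(p)+\beta_{k+1}$.

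Choose $a$ large. Adjoin the same $a-\beta_{k+1}$ new elements to every set $X(p)$, and add unused elements until the ground set has size $2a$. Every vertex now has size $a+\ell(p)$. We have obtained a gadget $H\subseteq Q_{2a}$ with $\sigma(H)>0$.

Proposition 2 gives $\pi_\square(C_4)\ge1/2+\varepsilon$, where
$$\varepsilon=\frac{\gamma\,\sigma(H)}{50\cdot2^{a^2+a}}>0.$$
Since $\operatorname{ex}(Q_n,C_4)/(n2^{n-1})$ is nonincreasing, the same lower bound holds for every $n$. $\blacksquare$

Together with [16], this gives $1/2<\pi_\square(C_4)<0.59088405$. The exact value remains open.
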